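\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{ques}[thm]{Question}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Sd}{\mathbb{S}^d}
\newcommand{\Dd}{\mathbb{D}^{d+1}}
\newcommand{\Hd}{\mathbb{H}^{d+1}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\K}{\mathsf{K}}
\newcommand{\I}{\mathsf{I}}
\newcommand{\bo}{\mathbf{0}}
\newcommand{\hd}{d_{\mathbb{H}}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Leb}{Leb}
\DeclareMathOperator{\jet}{jet}
\DeclareMathOperator{\Span}{span}
\renewcommand{\epsilon}{\varepsilon}
\renewcommand{\phi}{\varphi}
\renewcommand{\geq}{\geqslant}
\renewcommand{\leq}{\leqslant}

\title{Horoball counting near manifolds and\\ Khintchine's theorem for Kleinian groups}
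\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For a Kleinian group of finite covolume, theorems of Patterson and Sullivan say how well a typical point of the boundary sphere is approximated by the orbit of a parabolic or hyperbolic fixed point. Beresnevich, Ghosh, Simmons and Velani conjectured that typical points of every nondegenerate submanifold obey the same law. We prove this conjecture, the `Dream Theorem for Kleinian groups', in all dimensions and codimensions, and for arithmetic and non-arithmetic groups alike. The main step is to show that such submanifolds equidistribute exponentially fast under the geodesic flow, which gives a rate in a theorem of Shah.

As applications, we count the horoballs of a given size based in a neighbourhood of a submanifold which is much thinner than the horoballs themselves, we extend Sullivan's logarithm law to submanifolds, and we prove Khintchine's theorem for intrinsic rational approximation on submanifolds of spheres.
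\end{abstract}

\section{Introduction}

\subsection{Lattices, horoballs and geodesics}

Let $d\geq2$, and let $G$ be the group of orientation preserving isometries of the Poincar\'e ball $(\Dd,\hd)$, which has centre $\bo$ and boundary $\Sd\subseteq\R^{d+1}$. Throughout, $\Gamma\leq G$ is a \emph{lattice}, that is, a geometrically finite Kleinian group whose limit set is $\Sd$. Its Poincar\'e exponent is $d$ and its Patterson--Sullivan measure is Lebesgue measure. Let $P$ be the (possibly empty) set of parabolic fixed points, and fix a $\Gamma$-invariant family $\{H_p\}_{p\in P}$ of disjoint horoballs which avoid $\bo$.

For $z\in\Sd$ and $T\geq0$, let $z_T$ be the point at distance $T$ along the ray from $\bo$ to $z$, and let $v_T(z)$ be the unit tangent vector of the ray there. We write $\nu$ for the normalised Liouville measure on $\Gamma\backslash T^1\Dd$, and identify functions on this space with $\Gamma$-invariant functions on $T^1\Dd$. The norm $\|f\|$ of such a function is the sum of its supremum norm and its Lipschitz constant.

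We use two further models. One is the upper half-space $\Hd=\R^d\times(0,\infty)$, with $\bo$ placed at $(0,1)$. The other is the linear action of $G=\mathrm{SO}(d+1,1)^\circ$ on $\R^{d+2}$ with its Lorentz form $\langle\cdot,\cdot\rangle$. Here $z\in\Sd$ is represented by the null vector $\hat z=(z,1)$, we have $\langle\hat z,\hat z'\rangle=-|z-z'|^2/2$, and the operator norm of $g\in G$ is $\|g\|=e^{\hd(\bo,g\bo)}$.

\subsection{Notation}

Both $A\lesssim B$ and $A=O(B)$ mean that $|A|$ is at most a constant multiple of $B$, and $A\approx B$ means $A\lesssim B\lesssim A$. Constants may depend on $\Gamma$ and on the submanifold being studied. We write $|H_p|$ for the Euclidean diameter of $H_p$ in the ball model, $\dist$ for Euclidean distance, and $\Leb$ for Lebesgue measure.

\subsection{Counting horoballs}

Stratmann and Velani \cite{SV} determined how many horoballs there are of each size, and Fraser and Stuart \cite{FS} localised this count to small balls. Both papers treat general geometrically finite groups. For a lattice with cusps, \cite[Theorem 2.1]{FS} says that, for small fixed $\tau$,
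\begin{equation}\label{FS}
\#\{p\in P\cap B(z,R)\mid \tau r\leq|H_p|<r\}\approx_\tau r^{-d}R^d
\end{equation}
when $R$ is small and $r$ is a power of $\tau$ which is small compared with $R^2$. In other words, the count is $r^{-d}$ times the measure of the region.

We ask what happens when the ball is replaced by the $R$-neighbourhood of a submanifold. For Diophantine approximation one needs $R$ to be much \emph{smaller} than $r$. A ball of radius $R$ then contains at most one of the points being counted, and so the answer cannot be assembled from counts in balls.

\subsection{Khintchine's theorem and the manifold problem}

Let $y$ be a parabolic or hyperbolic (loxodromic) fixed point of $\Gamma$, and write $L_g=(1-|g\bo|^2)^{-1}\approx\|g\|$. For a non-increasing function $\psi:[1,\infty)\to[0,\infty)$, set
\[
W_y(\psi)=\{z\in\Sd\mid |z-g(y)|<\psi(L_g)\text{ for infinitely many }g\in\Gamma\}.
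\]
This set is null or has full measure according as
\begin{equation}\label{series}
\sum_{q=1}^\infty\psi(q)^d\,q^{d-1}
\end{equation}
converges or diverges. The result goes back to Patterson \cite{Pat} and Sullivan \cite{Sul}; see \cite{BDV} for this form of it.

A submanifold $\M\subseteq\Sd$ is \emph{nondegenerate} if, near almost every point, it has a $C^l$ parametrisation whose partial derivatives of orders $1,\dots,l$ span $\R^{d+1}$, for some $l\geq2$. A connected analytic submanifold is nondegenerate exactly when it lies in no proper subsphere. Beresnevich, Ghosh, Simmons and Velani \cite[Conjecture 3]{BGSV} conjectured that \eqref{series} also decides the measure of $W_y(\psi)\cap\M$ in every nondegenerate $\M$. They called this the \emph{Dream Theorem for Kleinian groups}, and singled out analytic curves in $\mathbb{S}^2$ as a first case \cite[Conjecture 3B]{BGSV}. Their Theorem 2 gives measure zero under the stronger hypothesis in which $d$ is replaced by $\dim\M$ in \eqref{series}. For the analogous problem concerning $\mathbb{Q}^d\subseteq\R^d$, see the work of Beresnevich \cite{Ber} and of Beresnevich and Yang \cite{BY}.

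\subsection{Expanding submanifolds}

Shah \cite{Shah1,Shah2} proved that nondegenerate curves equidistribute with respect to $\nu$ when pushed by the geodesic flow. His proof uses Ratner's measure classification and gives no rate. A rate is needed here, because the targets which describe $W_y(\psi)$ shrink.

Polynomial rates in Ratner's theorem are now known in several cases. Lindenstrauss, Mohammadi and Wang \cite{LMW} treat arithmetic quotients of $\mathrm{SL}_2(\mathbb{C})$, which corresponds to $d=2$; see \cite{Yang,LMWY} for other groups of absolute rank two. Lin's theorem \cite{Lin} covers horospheres of $\mathrm{SO}(d,1)$ in arithmetic quotients of $\mathrm{SO}(d+1,1)$, which corresponds to hypersurfaces. For a curve with $d\geq3$, the relevant subgroup $\mathrm{SO}(2,1)$ has an infinite centraliser and lies in continuous families of intermediate subgroups. Lindenstrauss, Mohammadi and Yang \cite{LMY} have outlined a treatment of intermediate subgroups for arithmetic quotients of products of $\mathrm{SL}_2$. We use none of these theorems, but we do borrow ideas from this line of work, as explained at the start of Section \ref{proofs}.

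\section{Results and applications}

We begin with the two main theorems. Three applications follow, to horoball counting, cusp excursions and rational points on spheres.

\subsection{Main results: Khintchine's theorem and equidistribution}

We need less than nondegeneracy. Let $1\leq m\leq d$. We call $\phi:[0,1]^m\to\Sd$ an \emph{admissible chart} if it is a $C^{1+\beta}$ embedding for some $\beta\in(0,1]$ and there is $a>0$ such that
\begin{equation}\label{adm}
\Leb\{x\mid|\omega(\hat\phi(x))|\leq\rho\|\omega\|\}\lesssim\rho^a
\end{equation}
for all $\rho>0$ and all non-zero linear functionals $\omega$ on $\R^{d+2}$. Thus only a small part of the image lies close to any one subsphere. A submanifold of $\Sd$ is \emph{admissible} if almost every point has a neighbourhood which is the image of an admissible chart. Nondegenerate submanifolds are admissible, by \cite[Proposition 3.4]{KM98}.

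\begin{thm}\label{dream}
Let $\Gamma$ be a lattice, $y$ a parabolic or hyperbolic fixed point of $\Gamma$, and $\psi$ a non-increasing function. Let $\M\subseteq\Sd$ be an admissible submanifold, for example a nondegenerate one. Then $W_y(\psi)\cap\M$ has zero measure in $\M$ if \eqref{series} converges, and full measure in $\M$ if \eqref{series} diverges.
\end{thm}

This proves \cite[Conjectures 3 and 3B]{BGSV}. In Section \ref{proofdream} we deduce it from the following theorem.

\begin{thm}\label{equi}
Let $\Gamma$ be a lattice, $\phi$ an admissible chart and $c\in(0,1)$. There exists $\kappa>0$ such that
\[
\left|\int_{[0,1]^m}w(x)f\big(v_T(\phi(x))\big)\,dx-\int_{[0,1]^m}w\,dx\int f\,d\nu\right|\lesssim_c e^{-\kappa T}\|f\|
\]
for all $T\geq0$, all bounded Lipschitz functions $f$ on $\Gamma\backslash T^1\Dd$, and all $w:[0,1]^m\to[-1,1]$ with Lipschitz constant at most $e^{(1-c)T}$.
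\end{thm}

The proof occupies Sections \ref{complexity}--\ref{proofequi}. It is by contradiction, and so it gives no numerical value for $\kappa$.

\subsection{Application: counting horoballs near manifolds}

The principle behind \eqref{FS} remains true for neighbourhoods which are thinner than the horoballs by a power.

\begin{thm}\label{count}
Suppose $P\neq\emptyset$, and let $\M$ be the image of an admissible chart of dimension $m$. There exists $\kappa>0$ such that, for all $\tau\in(0,1)$, all sufficiently small $r>0$ and all $R\in[r^{1+\kappa},r]$,
\[
\#\{p\in P\mid\dist(p,\M)\leq R,\ \tau r\leq|H_p|<r\}\approx_\tau r^{-d}R^{d-m}.
\]
\end{thm}

\begin{proof}
Given a unit vector $v$, move it by an isometry to the downward vector at $(0,1)\in\Hd$. Then $H_p$ becomes a horoball with some base point $x_p$ and diameter $D_p$, where $|x_p|$ and $D_p$ depend only on $v$. Put $\epsilon=R/r$ and
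\[
f(v)=\sum_{p\in P}\chi_1(D_p)\chi_2(|x_p|/\epsilon),
\]
where $\chi_1$ and $\chi_2$ are non-negative Lipschitz bump functions with compact support in $(0,\infty)$ and $[0,\infty)$ respectively. By disjointness only boundedly many terms are non-zero, so $\|f\|\lesssim1/\epsilon$. Averaging over $\Gamma\backslash G$ turns the counting measure on $\{H_p\}$ into a $G$-invariant Radon measure on the space of horoballs, which must be a multiple of $D^{-d-1}\,dD\,dx$. Hence $\int f\,d\nu\approx\epsilon^d$. Define $T$ by $r=2e^{-T}$. If $\kappa$ is small enough, then Theorem \ref{equi} gives
\[
\int f\big(v_T(\phi(x))\big)\,dx\approx\epsilon^d.
\]
For $v=v_T(z)$ we have $D_p=(1+O(r))|H_p|/r$ and $|x_p|=(1+O(r))|z-p|/r$, as long as these quantities are bounded. If $\chi_1=1$ on $[\tau/2,2]$ and $\chi_2=1$ on $[0,3]$, then every point being counted contributes $\gtrsim R^m$ to the integral. If $\chi_1$ is supported in $(\tau,1)$ and $\chi_2$ in $[0,1/2]$, then only these points contribute, and each contributes $\lesssim R^m$. So the count is $\approx_\tau\epsilon^dR^{-m}$.
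\end{proof}

\begin{ques}
For a given lattice and a nondegenerate analytic submanifold, what is the supremum of the exponents $\kappa$ allowed in Theorem \ref{count}?
\end{ques}

\subsection{Application: the logarithm law on manifolds}

Sullivan's logarithm law \cite{Sul} is the case $\M=\Sd$ of the next result.

\begin{cor}\label{loglaw}
If $P\neq\emptyset$ and $\M$ is admissible, then for almost every $z\in\M$
\[
\limsup_{T\to\infty}\frac{\hd(z_T,\Gamma\bo)}{\log T}=\frac1d.
\]
\end{cor}

\begin{proof}
Up to a bounded error, $\hd(z_T,\Gamma\bo)$ is the depth of $z_T$ in the horoball containing it, or zero if there is none. A ray which meets $H_p$ enters at time $\log(1/|H_p|)+O(1)$, and then descends at unit speed, up to a bounded error, to its greatest depth $\log(|H_p|/|z-p|)+O(1)$. Moreover, if $p\in\Gamma y$, then the least $L_g$ with $g(y)=p$ is $\approx1/|H_p|$; see \cite[Section 2.1]{BGSV}. Now apply Theorem \ref{dream} to each of the finitely many cusps, with $\psi(q)=q^{-1}(\log2q)^{-b}$ for $b=1/d$ and for $b>1/d$.
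\end{proof}

Some hypothesis concerning subspheres is necessary. If $\Gamma=\mathrm{PSL}(2,\Z[i])$ and $\M$ is the real line, then the rays follow the modular surface, and the upper limit is almost surely $1$ instead of $1/2$.

\subsection{Application: rational points on spheres}

Kleinbock and Merrill \cite{KMer} proved a Khintchine theorem for approximation by rational points lying on $\Sd$. We can now restrict this theorem to submanifolds.

\begin{cor}\label{spheres}
Let $\M\subseteq\Sd$ be admissible and $\psi$ non-increasing. The set of $z\in\M$ such that $|z-\mathbf{p}/q|<\psi(q)$ for infinitely many reduced rational points $\mathbf{p}/q\in\Sd$ has zero or full measure in $\M$ according as \eqref{series} converges or diverges.
\end{cor}

\begin{proof}
Let $\Gamma$ be the lattice of integer matrices in $G$. Its parabolic points are the rational points of $\Sd$, and they form finitely many orbits. In the hyperboloid model we may take $H_{\mathbf{p}/q}=\{x\mid|\langle x,(\mathbf{p},q)\rangle|<c\}$ for a small constant $c$, so that $|H_{\mathbf{p}/q}|\approx1/q$. Replacing $\psi(q)$ by $\psi(Cq)$ does not affect the convergence of \eqref{series}, and so Theorem \ref{dream} applies.
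\end{proof}

\section{Remaining proofs}\label{proofs}

Here is the plan for Theorem \ref{equi}. We zoom in on a curve and use $\Gamma$ to bring each small piece back to unit size, where it resembles a circular arc. If equidistribution fails, then these arcs form a family of less than full dimension (Section \ref{proofequi}). The dimension cannot decrease with time, and so it is almost constant over a long range of earlier times (Section \ref{growth}). This forces the arcs to lie near subspheres. We show that these subspheres are close to algebraic ones, which have to fit together exactly. The original curve therefore comes too close to a single algebraic subsphere (Section \ref{algebraic}).

Several ingredients have precedents. Passing from large dimension to equidistribution by a spectral gap follows Venkatesh \cite{Ven} and \cite{LMW}. Lemma \ref{third}, and its use in Section \ref{growth}, are versions of the subcritical projection estimates in \cite{BH,LMY}. Lemma \ref{inverse} is akin to the projection theorem with obstructions announced in \cite{LMY}, and its proof uses an entropy inequality of Kaimanovich and Vershik \cite{KV}. We keep track of dimensions with Hrushovski's coarse dimension \cite{Hru,BB}, much as Lutz and Stull \cite{LS} use Kolmogorov complexity in projection theory. For other deductions of Khintchine theorems from exponential mixing or equidistribution, see \cite{KM99,KL,BHZ}.

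\subsection{Complexity}\label{complexity}

We will have a sequence of counterexamples. For each of them, expand the ordered field $\R$ by a predicate for $\Z$ and by symbols for the countably many constants, sets and functions that we use, such as the curve and an enumeration of $\Gamma$. Then repeatedly add a function symbol for the number of solutions of each formula, with value $-1$ if there are infinitely many. Until the end of Section \ref{algebraic} we work in an ultraproduct of these structures along a non-principal ultrafilter on $\mathbb{N}$. First-order statements transfer to the ultraproduct, and it is countably saturated.

One of the constants is an infinite number $Q$ such that $Q^\sigma$ is a power of $2$ for every rational $\sigma>0$. We write $o(1)$ for an infinitesimal, and call a vector or matrix \emph{moderate} if its norm is at most $Q^{o(1)}$. All times and precisions, denoted by $t,\tau,\ell,n,\sigma$, are ordinary positive rationals. For a vector $x$, let $[x]_\sigma$ be obtained by rounding each coordinate down to $Q^{-\sigma}\Z$.

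For finite tuples $a$ and $b$, the \emph{complexity} of $a$ over $b$ is
\[
\K(a\mid b)=\inf\{\sigma\mid a\text{ lies in a set which is definable from }b\text{ and has at most }Q^\sigma\text{ elements}\}.
\]
We write $\K(a)$ if $b$ is empty. Matrices and subspaces are regarded as tuples, and every tuple below has finite complexity. Clearly $\K(a\mid b,c)\leq\K(a\mid b)$. The following facts are standard; see \cite[Section 2]{BB}.

\begin{lem}\label{calculus}
\begin{enumerate}[(i)]
\item $\K(a,b\mid c)=\K(b\mid c)+\K(a\mid b,c)$.
\item A set which is definable from $b$ and has $Q^{\sigma+o(1)}$ elements contains an element $a$ with $\K(a\mid b)=\sigma$.
\item Given $a,b,c$, there exists $a'$ such that $(a',b)$ satisfies the same formulae as $(a,b)$ and $\K(a'\mid b,c)=\K(a\mid b)$.
\end{enumerate}
\end{lem}

\begin{proof}
In (i) we suppress $c$. Suppose $b\in Y$ and $a\in X_b$, where $\#X_b\leq Q^\sigma$. Then $(a,b)$ lies in the set of $(a',b')$ with $b'\in Y$, $a'\in X_{b'}$ and $\#X_{b'}\leq Q^\sigma$, which has at most $Q^\sigma\#Y$ elements. Conversely, suppose $(a,b)\in X$ and $\sigma<\K(a\mid b)$, where we allow negative $\sigma$. Then $b$ is one of the at most $Q^{-\sigma}\#X$ points whose fibre in $X$ has more than $Q^\sigma$ elements.

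For (ii) and (iii), finitely many sets of size at most $Q^{\sigma'}$, with $\sigma'<\sigma$, cannot cover a set of size at least $Q^{\sigma+o(1)}$. By saturation we can therefore avoid all of the countably many small definable sets, while satisfying all of the required formulae.
\end{proof}

We call $a'$ in (iii) a \emph{copy of $a$ over $b$, independent of $c$}. All estimates for $(a,b)$, including those on complexities, also hold for $(a',b)$. By \emph{independent copies} over $b$ we mean that each copy is chosen independent of the preceding ones.

We say that $b$ \emph{determines} $a$ if $\K(a\mid b)=0$, and write $a\sim b$ if each determines the other. For example, $b$ determines $[x]_\sigma$ if $x$ is within $Q^{-\sigma+o(1)}$ of a point definable from $b$. The \emph{mutual information} of $a$ and $b$ is $\I(a;b)=\K(a)+\K(b)-\K(a,b)$. A finite family $(a_i)$ is \emph{$\eta$-independent} if $\sum_i\K(a_i)\leq\K((a_i)_i)+\eta$.

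The usual entropy inequalities follow from Lemma \ref{calculus}(i). In particular, $\eta$-independence passes to tuples determined by disjoint subfamilies, and
\begin{align}
\K(a,b)+\K(c)&\leq\K(a)+\K(b)\quad\text{if each of $a$ and $b$ determines $c$},\label{submod}\\
2\K(a,b,c)&\leq\K(a,b)+\K(b,c)+\K(a,c).\label{shearer}
\end{align}
All of this also holds over a fixed tuple.

\subsection{Values of quadratic polynomials}

Let $X(r)=X_0+X_1r+X_2r^2$ have moderate coefficients in $\R^d$, and let $b$ be a tuple. We call $r\in[0,1]$ \emph{random for $(X,b)$} if $\I(r;X,b)=0$ and $\K([r]_\sigma)=\sigma$ for all $\sigma\leq1$. In this section $r$ is random for $(X,b)$, and $r_1=r,r_2,r_3,r_4$ are independent copies of $r$ over $(X,b)$. Then $(X,b),r_1,\dots,r_4$ are $0$-independent. In particular, $|r_i-r_j|=Q^{o(1)}$ for $i\neq j$.

\begin{lem}\label{third}
For $\sigma\leq1$,
\[
\K([X(r)]_\sigma\mid b,r)\geq\tfrac13\K([X]_\sigma\mid b),\qquad
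\K([X(r)]_\sigma,[X'(r)]_\sigma\mid b,r)\geq\tfrac23\K([X]_\sigma\mid b).
\]
\end{lem}

\begin{proof}
Work at precision $\sigma$ and over $(b,r_1,r_2,r_3)$, which leaves $\K([X]_\sigma\mid b)$ unchanged. The three values $X(r_i)$ determine $X$, and this gives the first bound. For the second, put
\[
X_{ij}=X_0+X_1\frac{r_i+r_j}2+X_2r_ir_j=X(r_i)+\frac{r_j-r_i}2X'(r_i).
\]
The vectors $X_{12},X_{13},X_{23}$ determine $X$, since the relevant determinant is $\pm\frac12\prod_{i<j}(r_i-r_j)$. The pair $(X(r_i),X'(r_i))$ determines the two of them which involve $i$. Now apply \eqref{shearer}.
\end{proof}

If the first bound is nearly attained, then the values lie near an affine subspace about which they carry little information.

\begin{lem}\label{inverse}
Let $k\geq1$ and $\eta>0$ be real, let $j=\lceil k\rceil$, and let $n\leq1$. Suppose that
\[
\K([X]_\sigma\mid b)\geq3k\sigma-\eta\quad\text{and}\quad\K([X(r)]_\sigma\mid b,r)\leq k\sigma+\eta\qquad\text{for all }\sigma\leq n.
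\]
Then $(j-k)n=O(\eta)$, and there is an affine subspace $E\subseteq\R^d$ of dimension at most $j$ with
\[
\dist(X(r),E)\leq Q^{-n+O(\eta)},\qquad\K([X(r)]_n\mid b,r,E)\geq kn-O(\eta).
\]
The implicit constants depend only on $k$.
\end{lem}

\begin{proof}
Let $B,A,C$ be $[X(r_1)]_n,[X(r_2)]_n,[X(r_3)]_n$ respectively. Over $(b,r_1,r_2,r_3)$ and at precision $\sigma\leq n$, each has complexity at most $k\sigma+\eta$, and together they have complexity at least $3k\sigma-\eta$. From now on we work over $(b,r_1,r_2,r_3,C)$. It follows that
\begin{equation}\label{ABC}
\K(A),\K(B)\leq kn+\eta,\qquad\K(A,B)\geq2kn-O(\eta),\qquad\K([B]_\sigma)\geq k\sigma-O(\eta),
\end{equation}
and that $r_4$ is independent of $(A,B)$. By Lagrange interpolation,
\[
X(r_4)=\mu\big(X(r_2)+\lambda X(r_1)\big)+\mu'X(r_3),\qquad\lambda=-\frac{(r_2-r_3)(r_4-r_2)}{(r_1-r_3)(r_4-r_1)},
\]
where $\lambda,\mu^{\pm1},\mu'$ are moderate functions of the $r_i$. So $Y=[A+\lambda B]_n$ satisfies $\K(Y\mid r_4)\leq kn+\eta$. Also $[\lambda]_n\sim[r_4]_n$, and hence $\K([\lambda]_n)=n$.

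Let $(A',B')$ be a copy of $(A,B)$ over $(Y,r_4)$, independent of $(A,B)$. Then
\begin{equation}\label{shift}
A'=A+\lambda(B-B')+O(Q^{-n}),
\end{equation}
so $(A,B,B',r_4)$ determines $A'$. Consequently
\[
\K(A,B,B',r_4)=\K(r_4)+\K(A,B)+\K(A,B\mid Y,r_4)\geq\K(r_4)+3kn-O(\eta).
\]
Thus $A,B,B',\lambda$ are $O(\eta)$-independent. Take $j+1$ independent copies $(B_i,B_i',\lambda_i)$ of $(B,B',\lambda)$ over $A$, labelled so that the original triple has index $j+1$. The family consisting of $A$ and all of the $B_i,B_i',\lambda_i$ is $O(\eta)$-independent. Put
\[
v_i=B_i-B_i',\qquad\Delta_i=[\lambda_iv_i]_n,\qquad S_i=\Delta_1+\dots+\Delta_i,\qquad S_0=0.
\]
By \eqref{shift} we have $\K(A+\Delta_i)=\K(A')=\K(A)$. Each of the pairs $(A+S_{i-1},\Delta_i)$ and $(A+\Delta_i,S_{i-1})$ determines $A+S_i$, and together they determine $(A,S_{i-1},\Delta_i)$. So \eqref{submod} gives $\K(A+S_i)\leq\K(A+S_{i-1})+O(\eta)$, and therefore
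\begin{equation}\label{sum}
\K(S_{j+1}\mid A)\leq\K(A+S_{j+1})\leq kn+O(\eta).
\end{equation}

Define real numbers $\sigma_i\in[0,n]$ by
\[
\max\{Q^{-n},\dist(v_i,\Span(v_1,\dots,v_{i-1}))\}=Q^{-\sigma_i+o(1)}.
\]
Suppose we know $S_{j+1}$, all of the $v_l$, and $[\lambda_l]_n$ for $l>i$. Projecting orthogonally to $v_1,\dots,v_{i-1}$ then locates $\lambda_i$ to within $Q^{-n+\sigma_i+o(1)}$, so the remaining complexity of $[\lambda_i]_n$ is at most $\sigma_i$. On the other hand, the $[\lambda_i]_n$ have joint complexity at least $(j+1)n-O(\eta)$ over $A$ and the $v_l$. Using \eqref{sum}, we get
\[
(j+1)n\leq kn+\sigma_1+\dots+\sigma_{j+1}+O(\eta).
\]
If $i\leq j$ and $\sigma<\sigma_i$, then $B_i$ is within $Q^{-\sigma}$ of $B_i'+\Span(v_1,\dots,v_{i-1})$. This affine space has mutual information $O(\eta)$ with $B_i$, so \eqref{ABC} gives $k\sigma\leq(i-1)\sigma+O(\eta)$. Since $k>j-1$, we obtain $\sigma_i=O(\eta)$ for $i\leq j$. Hence
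\[
(j-k)n+(n-\sigma_{j+1})=O(\eta),
\]
and both terms on the left are non-negative. The space $E=B'+\Span(v_1,\dots,v_j)$ is within $Q^{-\sigma_{j+1}+o(1)}$ of $B$ and satisfies $\I(E;B)=O(\eta)$, as required.
\end{proof}

\subsection{Zooming in on a curve}\label{zoom}

The following data are fixed until the end of Section \ref{algebraic}. In the half-space model, let $\phi:[0,1]\to\R^d$ be a bounded bi-Lipschitz curve with $\phi'(s)=\Theta(s)e_1$. Here the $\Theta(s)$ are orientation preserving linear similarities, $\Theta^{\pm1}$ is bounded, and $\Theta$ is $\beta$-H\"older. All of these bounds are ordinary real numbers. Fix a translate of the grid $Q^{-3}\Z$. These objects are named in the language. Finally, let $s\in[0,1]$ be a grid point with
\[
\K(s)=3.
\]

Let $a_t$ and $\Phi_t(s)$ be the elements of $G$ given by
\[
a_t(x)=Q^{-t}x,\qquad\Phi_t(s)(x)=\phi(s)+Q^{-t}\Theta(s)x.
\]
For $t\leq1$, let $g_t$ be the first element of $\Gamma$ which minimises $\hd(g_t\bo,\Phi_t(s)\bo)$. Put
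\[
F_t=g_t^{-1}\Phi_t(s),\qquad\xi_t=F_t(0),\qquad\zeta_t=F_t(\infty),
\]
where we regard $\xi_t$ and $\zeta_t$ as points of $\Sd$. All of these are definable from $s$, and
\begin{equation}\label{cocycle}
g_{t,t+\tau}:=g_t^{-1}g_{t+\tau}=F_ta_\tau F_{t+\tau}^{-1}.
\end{equation}

For $F\in G$, let $\jet F$ consist of the value and the first two derivatives at $r=0$ of the parametrised circle $r\mapsto F(re_1)\in\Sd$. Let $Z$ be the group of rotations of $\R^d$ fixing $e_1$. Then $\jet$ identifies $G/Z$ with the $3d$-dimensional manifold of $2$-jets of immersed curves in $\Sd$. Let $J_t(n_0,n_1,n_2)$ be $\jet F_t$ with its three components rounded at precisions $n_0\geq n_1\geq n_2>0$, and let $J_t(n)=J_t(n,n,n)$. We study the quantities
\[
\alpha(t,n)=\K(J_t(n)),\qquad h(t,n)=\K([\xi_t]_n),\qquad h^*(t,n,\tau)=\K([\xi_t]_{n+\tau}\mid J_t(n)).
\]

\begin{lem}\label{geometry}
Provided that all times lie in $(0,1]$, the following hold.
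\begin{enumerate}[(i)]
\item $F_t$ is moderate.
\item $[\xi_t]_\tau\sim g_{t,t+\tau}\sim[\zeta_{t+\tau}]_\tau$, and $h(t,\tau)\geq\tau$.
\item If $n>\tau$, then $J_{t+\tau}(n)\sim J_t(n+\tau,n,n-\tau)$.
\end{enumerate}
\end{lem}

\begin{proof}
(i) The group acts cocompactly outside the horoballs, so we only have to bound the depth of $(\phi(s),Q^{-t})$ in a horoball. Let this horoball have base point $p$ and diameter $D$ in $\Hd$. The point $(\phi(s'),Q^{-t})$ has depth at least $\Delta$ exactly when
\[
|\phi(s')-p|^2+Q^{-2t}\leq e^{-\Delta}DQ^{-t}.
\]
Since $\bo\notin H_p$, we have $D\leq1+|p|^2$, and so $D\lesssim1$ if such an $s'$ exists. For large $\Delta$, these parameters $s'$ lie in an interval of length $\approx e^{-\Delta/2}(DQ^{-t})^{1/2}\geq Q^{-t}$. If there are any, then the parameters whose point lies in $H_p$ include an interval of length $\gtrsim(DQ^{-t})^{1/2}$. The latter intervals are disjoint as $p$ varies, so $O(e^{-\Delta/2}Q^3)$ grid points have depth at least $\Delta$. As $\K(s)=3$, the depth for $s$ is less than $\epsilon\log Q$ for every rational $\epsilon>0$.

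(ii) By (i) and \eqref{cocycle}, $g_{t,t+\tau}\bo$ is within distance $o(1)\log Q$ of the point at distance $\tau\log Q$ along the ray from $\bo$ to $\xi_t$. A ball of such a radius contains at most $Q^{o(1)}$ orbit points, and in this position its shadow has diameter at most $Q^{-\tau+o(1)}$. This proves the first equivalence, and the same argument for $g_{t,t+\tau}^{-1}$ proves the second. Similarly $g_t\sim[\phi(s)]_t\sim[s]_t$, so $\K(g_t)=t$. Hence $\K(g_{t,t+\tau})\geq\K(g_{t+\tau})-\K(g_t)=\tau$.

(iii) Let $F$ be moderate, so that the derivatives of $F^{\pm1}$ on $\Sd$ are moderate. By the chain rule, the components of $\jet\tilde F-\jet F$ are at most $Q^{-n_i+o(1)}$ if and only if the same holds for $\jet(F^{-1}\tilde F)-\jet(\mathrm{id})$, which we may compute in $\R^d$. In that case $F^{-1}\tilde F$ is within $Q^{-n_2+o(1)}$ of $Z$. Since $Z$ fixes $\infty$, it follows that $J_{t+\tau}(n)$ determines $[\zeta_{t+\tau}]_n$. By (ii), both sides of (iii) therefore determine $g_{t,t+\tau}$. It remains to note that $F_{t+\tau}=g_{t,t+\tau}^{-1}F_ta_\tau$, and that $F\mapsto a_\tau^{-1}Fa_\tau$ multiplies the three components of a jet in $\R^d$ by $Q^\tau$, $1$ and $Q^{-\tau}$.
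\end{proof}

By (i), the function $n\mapsto\alpha(t,n)$ tends to $0$ as $n\to0$. It is also non-decreasing and Lipschitz, with a constant depending only on $d$.

\subsection{Growth of complexity}\label{growth}

We first express the fine structure of $J_t$ in terms of a quadratic polynomial.

\begin{lem}\label{linear}
Let $t\leq1$ and $n\leq\beta t/2$. There are a tuple $b$, a quadratic polynomial $X$ with moderate coefficients, a number $r$ which is random for $(X,b)$, and a moderate $F^0\in G$ definable from $b$, such that $b\sim J_t(n)$ over $r$ and
\begin{equation}\label{position}
(F^0)^{-1}(\xi_t)=re_1+Q^{-n}X(r)+O(Q^{-2n+o(1)}).
\end{equation}
Moreover, for $\sigma\leq n$,
\begin{align*}
\K([X]_\sigma\mid b)&=\alpha(t,n+\sigma)-\alpha(t,n),\\
\K([X(r)]_\sigma\mid b,r)&=h^*(t,n,\sigma),\\
\K([X(r)]_\sigma,[X'(r)]_\sigma\mid b,r)&=\K(J_t(n+\sigma,n+\sigma,n)\mid J_t(n)).
\end{align*}
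\end{lem}

\begin{proof}
Choose $r\in Q^{t-3}\Z\cap[0,1]$ with $\K(r\mid s)=3-t$, and put $s'=s-Q^{-t}r$. This is a grid point, and it lies in $[0,1]$ because $\K(s)=3$ forces $s>Q^{-t}$. Since $\K(s',r)=6-t$ and $\K(s')\leq3$, we have $\I(r;s')=0$. Also $s'$ determines $g_t$, and hence it determines $F'=g_t^{-1}\Phi_t(s')$. By the H\"older condition, the affine map $(F')^{-1}F_t$ is within $O(Q^{-\beta t})$ of the translation by $re_1$. So, up to an error $Q^{-2n+o(1)}$, the jet of $F_t$ is the $2$-jet of $\rho\mapsto F'(\rho e_1)$ at $\rho=r$.

Let $b=[\jet F']_n$. The jet of a circle at any known parameter, at precision $n$, locates the corresponding element of $G/Z$ to within $Q^{-n+o(1)}$. Hence $b\sim J_t(n)$ over $r$. By semialgebraic choice there is $F^0\in G$, definable from $b$, with $[\jet F^0]_n=b$. Then $(F^0)^{-1}F'\in\exp(V)Z$ for a M\"obius vector field $V$ of size at most $Q^{-n+o(1)}$. M\"obius vector fields on $\R^d$ are polynomials of degree at most two, and so
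\[
(F^0)^{-1}F'(\rho e_1)=\rho e_1+Q^{-n}X(\rho)+O(Q^{-2n+o(1)})\quad\text{in }C^2[0,1].
\]
Here we may define $X$ by the Taylor expansion of the left side at $0$. Then $s'$ determines $(X,b)$, so $r$ is random for $(X,b)$, and \eqref{position} holds. By the chain rule, over $(b,r)$ we have
\begin{gather*}
J_t(n+\sigma,n,n)\sim[X(r)]_\sigma,\qquad J_t(n+\sigma)\sim[X]_\sigma,\\
J_t(n+\sigma,n+\sigma,n)\sim([X(r)]_\sigma,[X'(r)]_\sigma).
\end{gather*}
The three identities follow, because $\I(r;s)=0$ and $\I(r;X,b)=0$.
\end{proof}

Lemmas \ref{third} and \ref{linear} give, for $\tau\leq n\leq\beta t/2$,
\begin{equation}\label{onethird}
h^*(t,n,\tau)\geq\tfrac13\big(\alpha(t,n+\tau)-\alpha(t,n)\big).
\end{equation}
Next suppose that $2\tau\leq n\leq\beta t/2$ and $t+\tau\leq1$. By Lemma \ref{geometry}(iii), we can compute $\alpha(t+\tau,n)$ by revealing first $J_t(n-\tau)$, then $J_t(n,n,n-\tau)$, and then $[\xi_t]_{n+\tau}$. The second step contributes at least $\frac23(\alpha(t,n)-\alpha(t,n-\tau))$, by Lemmas \ref{third} and \ref{linear} at precision $n-\tau$. The third contributes at least $h^*(t,n,\tau)$. Thus
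\begin{equation}\label{step}
\alpha(t+\tau,n)\geq\tfrac13\alpha(t,n-\tau)+\tfrac23\alpha(t,n)+h^*(t,n,\tau).
\end{equation}
These inequalities have no error terms, so we can iterate them any finite number of times.

\begin{lem}\label{monotone}
Let $k(t)=\liminf_{n\to0}\alpha(t,n)/(3n)$, and suppose $t+\ell\leq1$.
\begin{enumerate}[(i)]
\item If $n\leq\beta t/4$, then $\alpha(t,n)\leq\alpha(t+\ell,n)$. In particular, $k(t)$ is non-decreasing.
\item If $\ell\leq\beta t/4$, then $\alpha(t,\ell)/3\leq h(t,\ell)\leq\ell\,k(t+\ell)$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $n\leq\beta t/4$, and take $\tau$ such that $L=\ell/\tau$ and $N=n/\tau$ are large integers.

(i) By \eqref{onethird} and \eqref{step}, for all $n'\in[n/2,2n]$,
\[
\alpha(t+\tau,n')\geq\tfrac13\big(\alpha(t,n'-\tau)+\alpha(t,n')+\alpha(t,n'+\tau)\big),
\]
and the same holds at later times. Consider a random walk from $n$ with $L$ independent steps, each uniform on $\{-\tau,0,\tau\}$. Its variance is at most $\ell\tau$. By Kolmogorov's inequality, it stays within a given distance $\sigma<n/2$ of $n$ with probability at least $1-\ell\tau/\sigma^2$. Iterating the displayed inequality and using $\alpha\geq0$, we get
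\[
\alpha(t+\ell,n)\geq(1-\ell\tau/\sigma^2)\,\alpha(t,n-\sigma).
\]
Now let $\tau\to0$ and then $\sigma\to0$.

(ii) We have
\begin{equation}\label{hstar}
h^*(t,n',\tau)\leq\K([\xi_t]_{n'+\tau}\mid[\xi_t]_{n'})=h(t,n'+\tau)-h(t,n').
\end{equation}
Summing over $n'=\tau,\dots,\ell-\tau$ and using \eqref{onethird} gives $3h(t,\ell)\geq\alpha(t,\ell)-\alpha(t,\tau)$. The lower bound follows on letting $\tau\to0$.

For the upper bound, write $\alpha_{i,j}=\alpha(t+i\tau,j\tau)$, and fix $2\leq j\leq N$. By Lemma \ref{geometry}(ii), the sequence of jets $J_{t+i\tau}(j\tau)$, $0\leq i\leq L$, determines $g_{t,t+\ell}$. By Lemma \ref{geometry}(iii), the complexity of the term with index $i+1$ over the term with index $i$ is at most $h^*(t+i\tau,j\tau,\tau)$. So \eqref{step} gives
\[
h(t,\ell)\leq\alpha_{0,j}+\sum_{i=0}^{L-1}h^*(t+i\tau,j\tau,\tau)\leq\alpha_{L,j}+\frac13\sum_{i=0}^{L-1}(\alpha_{i,j}-\alpha_{i,j-1}).
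\]
Averaging over $j$ and using (i), we obtain
\[
h(t,\ell)\leq O(n)+\frac{L}{3(N-1)}\,\alpha(t+\ell,n).
\]
Let $\tau\to0$, so that $L/(N-1)\to\ell/n$, and then take the lower limit as $n\to0$.
\end{proof}

\subsection{Algebraic subspheres}\label{algebraic}

Since $d\geq2$, there are a real number field $\mathbb{F}$ and a basis of $\R^{d+2}$ in which every element of $\Gamma$ has entries in $\mathbb{F}$. This consequence of rigidity does not require arithmeticity; see \cite[Chapters VI--VII]{Rag} for cocompact lattices and \cite[Theorem 0.11]{GR} otherwise. Fix such a basis. A vector, matrix or functional has \emph{height at most $H$} and \emph{degree at most $D$} if its coordinates are algebraic numbers with absolute multiplicative Weil height at most $H$ and degree at most $D$.

We need three standard facts about numbers of bounded degree and height at most $H\geq2$; see \cite[Chapter 1]{BG}. There are at most $H^{O(1)}$ of them. Each non-zero one has modulus between $H^{-O(1)}$ and $H^{O(1)}$ (Liouville's inequality). Finally, applying boundedly many field operations, and taking roots of polynomials of bounded degree, produces numbers of bounded degree and height at most $H^{O(1)}$.

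\begin{lem}\label{height}
Every $g\in\Gamma$ has height at most $(2\|g\|)^{O(1)}$.
\end{lem}

\begin{proof}
Let $N(g)$ be the sum, over the places of $\mathbb{F}$ with their usual weights, of the logarithm of the operator norm of $g$ for the maximum norm. This is subadditive and bounds the logarithmic height, so it suffices to show that $N(g)\lesssim1+\hd(\bo,g\bo)$.

Fix representatives of the finitely many cusps. The stabiliser of each has a subgroup of finite index consisting of the products $u_1^{m_1}\cdots u_d^{m_d}$ of $d$ independent translations. These are unipotent, so the entries of such a product are polynomials in $\mathbf{m}=(m_i)$, and $N\lesssim\log(2+|\mathbf{m}|)$. The product moves $\bo$ by $2\log(2+|\mathbf{m}|)+O(1)$. So the claim holds in these stabilisers.

In general, shrink the horoballs so that they are at distance at least $1$ from one another. Cut the geodesic from $\bo$ to $g\bo$ into $O(1+\hd(\bo,g\bo))$ pieces, each of which is either a complete excursion into a horoball or a segment of length at most $1$ outside the horoballs. Every cut point is within bounded distance of $\Gamma\bo$, and this expresses $g$ as a product with one factor for each piece. A short segment gives a factor from a fixed finite set. Up to multiplication on both sides by elements of such a set, an excursion gives an element of one of our stabilisers, with displacement equal to the length of the excursion up to $O(1)$. The claim follows by subadditivity.
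\end{proof}

The next proposition is the main step.

\begin{prop}\label{key}
There exists $D_0$, depending only on $\Gamma$, with the following property. In the setting of Section \ref{zoom}, suppose that
\[
\liminf_{n\to0}\frac{\alpha(1-n,n)}n<3d.
\]
Then for every $\Lambda\in\mathbb{N}$ there are a rational $\sigma>0$ and a non-zero functional $\omega$, of degree at most $D_0$ and height at most $Q^\sigma$, such that $|\omega(\hat\phi(s))|\leq Q^{-\Lambda\sigma}\|\omega\|$.
\end{prop}

\begin{proof}
Let $k=\lim_{t\to0}k(t)$. The hypothesis and Lemma \ref{monotone}(i) give $k<d$, while Lemmas \ref{geometry}(ii) and \ref{monotone}(ii) give $k\geq1$. In this proof, implicit constants in exponents and in complexity estimates depend only on $\Gamma$ and $k$.

Fix a rational $\epsilon>0$ which is small in terms of these constants. Choose $t_1\leq1/4$ with $k(3t_1)\leq k+\epsilon^2$, and let $t_0<t_1$ be arbitrary. Choose $n\leq\beta t_0/16$ so small that $\alpha(t_0/2,\ell)\geq3(k-\epsilon^2)\ell$ for all $\ell\leq2n$. Then Lemma \ref{monotone} gives
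\begin{equation}\label{flat}
(k-\epsilon^2)\ell\leq\alpha(t,\ell)/3\leq h(t,\ell)\leq(k+\epsilon^2)\ell\qquad\text{for }t\in[t_0/2,2t_1],\ \ell\leq2n.
\end{equation}
Put $\tau=\epsilon n$ and $\eta=\epsilon^2n$. Thus any term $O(\eta)$ is much smaller than $\tau$, and any term $O(\tau)$ is much smaller than $n$.

\medskip
\noindent\emph{Step 1: approximate subspheres.} We show that $k$ is an integer, and that for each $t\in[t_0,2t_1]$ there is a linear subspace $W_t\subseteq\R^{d+2}$ of dimension $k+2$ with
\begin{equation}\label{Wt}
\dist(\hat\xi_t,W_t)\leq Q^{-n+O(\eta)},\qquad\I(W_t;[\xi_t]_n)=O(\eta).
\end{equation}
Apply Lemma \ref{linear} at time $t-n$. By \eqref{flat} and \eqref{hstar}, the hypotheses of Lemma \ref{inverse} hold with error $O(\eta)$. So $\lceil k\rceil-k=O(\epsilon^2)$, and $k$ is an integer by the choice of $\epsilon$.

Let $E$ be given by Lemma \ref{inverse}, enlarged definably to dimension $k$ if necessary. By \eqref{position}, $\xi_{t-n}$ is within $Q^{-2n+O(\eta)}$ of the $k$-sphere
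\[
S=F^0\big((re_1+Q^{-n}E)\cup\{\infty\}\big).
\]
The map $g_{t-n,t}^{-1}$ sends $\xi_{t-n}$ to $\xi_t$ and is $Q^{n+o(1)}$-Lipschitz on $\Sd$. So the first part of \eqref{Wt} holds for $W_t=\Span\{\hat z\mid z\in g_{t-n,t}^{-1}S\}$.

The pair $(b,r)$ determines $g_{t-n,t}$, so $(b,r,E)$ determines $W_t$. Moreover, by Lemma \ref{geometry}(ii) and \eqref{position}, over $(b,r)$ we have
\[
[\xi_t]_n\sim g_{t-n,t+n}\sim[\xi_{t-n}]_{2n}\sim[X(r)]_n.
\]
Hence $\K([\xi_t]_n\mid W_t)\geq kn-O(\eta)$. As $\K([\xi_t]_n)\leq kn+\eta$, this proves \eqref{Wt}.

\medskip
\noindent\emph{Step 2: general position and uniqueness.} For $t\in[t_0,2t_1]$ and linear subspaces $W,W'$, we claim the following.
\begin{enumerate}[(a)]
\item If $\dim W\leq k+1$ and $\I(W;s)\leq\iota$, for a rational $\iota\in(0,n/3]$, then $\dist(\hat\xi_t,W)\geq Q^{-6\iota}$.
\item Suppose $W$ and $W'$ have dimension $k+2$, both pass within $Q^{-n+O(\tau)}$ of $\hat\xi_t$, and $\I(W,W';s)=O(\tau)$. Then they are within $Q^{-n+O(\tau)}$ of each other in the Grassmannian.
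\end{enumerate}

For (a), the points $z\in\Sd$ with $\dist(\hat z,W)\leq\rho^2$ lie within $O(\rho^2)$ of an affine space of dimension at most $k$. By Pythagoras' theorem they lie within $O(\rho)$ of a sphere of dimension at most $k-1$, or of a point. So they are covered by $O(\rho^{1-k})$ balls of radius $\rho$. If (a) failed, then taking $\rho=Q^{-3\iota}$ would give $h(t,3\iota)\leq\iota+3(k-1)\iota$, contrary to \eqref{flat}.

For (b), take independent copies $s_1,\dots,s_{k+2}$ of $s$ over $(W,W')$, and let $\xi^i$ be the point $\xi_t$ associated with $s_i$. Then $\I(s_i;s_1,\dots,s_{i-1})\leq\I(s;W,W')=O(\tau)$. Applying (a) to each $s_i$ and the span of $\hat\xi^1,\dots,\hat\xi^{i-1}$, we get
\[
|\hat\xi^1\wedge\dots\wedge\hat\xi^{k+2}|\geq Q^{-O(\tau)}.
\]
These vectors all lie within $Q^{-n+O(\tau)}$ of both $W$ and $W'$. So both subspaces are within $Q^{-n+O(\tau)}$ of their span.

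\medskip
\noindent\emph{Step 3: algebraic subspheres.} For $t\in[t_0,2t_1-\tau]$ we construct a subspace $V_t$ of dimension $k+2$, spanned by vectors of bounded degree and height at most $Q^{O(\tau)}$, such that
\begin{equation}\label{Vt}
\dist(\hat\xi_t,V_t)\leq Q^{-n+O(\tau)}.
\end{equation}
Let $W$ be a copy of $W_t$ over $[\xi_t]_n$, independent of $s$. Let $W'$ be a copy of $W_{t+\tau}$ over $[\xi_{t+\tau}]_n$, independent of $(s,W)$. The distance bounds in \eqref{Wt} persist, and $\I(W,W';s)=O(\eta)$. The element $g=g_{t,t+\tau}$ has complexity $O(\tau)$ and norm $Q^{\tau+o(1)}$, and sends $\xi_{t+\tau}$ to $\xi_t$. So (b) shows that $gW'$ is within $Q^{-n+O(\tau)}$ of $W$.

Take independent copies $s_0,\dots,s_{k+2}$ of $s$ over $(W,W')$. Write $g^{(i)},\xi^i,\zeta^i$ for the corresponding versions of $g,\xi_t,\zeta_{t+\tau}$. For $i\geq1$, put $\gamma_i=g^{(i)}(g^{(0)})^{-1}\in\Gamma$. Then
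\begin{equation}\label{almost}
\gamma_iW\text{ is within }Q^{-n+O(\tau)}\text{ of }W.
\end{equation}
Each $s_i$ has mutual information $O(\eta)$ with its predecessors. By Lemma \ref{geometry}(ii), $[\xi^i]_\sigma$ and $[\zeta^i]_\sigma$ have complexity at least $\sigma$ for $\sigma\leq\tau$. These facts and (a) give
\begin{equation}\label{separated}
|\xi^i-\xi^0|,\quad|\zeta^i-\zeta^0|,\quad|\hat\xi^1\wedge\dots\wedge\hat\xi^{k+2}|\ \geq\ Q^{-O(\eta)}.
\end{equation}

Up to a bounded error, the matrix $a_\tau$ is $Q^\tau$ times a projection of rank one. So \eqref{cocycle} gives, for $x\in\R^{d+2}$,
\[
g^{(i)}x=\mu_i\langle x,\hat\zeta^i\rangle\hat\xi^i+O(Q^{o(1)}|x|),\qquad
(g^{(0)})^{-1}x=\mu_0\langle x,\hat\xi^0\rangle\hat\zeta^0+O(Q^{o(1)}|x|),
\]
where $|\mu_i|=Q^{\tau+o(1)}$. By \eqref{separated}, $\gamma_i$ is therefore a scalar multiple of
\[
x\mapsto\pi_i(x)\hat\xi^i+\mathcal{E}_ix,\qquad\text{where}\quad\pi_i(x)=\frac{\langle x,\hat\xi^0\rangle}{\langle\hat\xi^i,\hat\xi^0\rangle},
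\]
with $\|\pi_i\|\leq Q^{O(\eta)}$ and $\|\mathcal{E}_i\|\leq Q^{-\tau+O(\eta)}$. Consider the projective action of $\gamma_i$ in the affine chart $\{\pi_i=1\}$. It maps the unit ball about $\hat\xi^i$ into the concentric ball of radius $Q^{-\tau/2}$, with Lipschitz constant at most $1/2$. So it has an attracting fixed point $p_i$ in the smaller ball. This is an eigenvector for a simple real eigenvalue. By Lemma \ref{height}, a non-zero multiple of $p_i$ has bounded degree and height at most $Q^{O(\tau)}$.

Let $x_i$ be the point of $W\cap\{\pi_i=1\}$ nearest to $p_i$. It lies in the unit ball about $\hat\xi^i$, by \eqref{Wt}. Its image under the projective action is within $|x_i-p_i|/2$ of $p_i$, and within $Q^{-n+O(\tau)}$ of $W\cap\{\pi_i=1\}$ by \eqref{almost}. Hence $|x_i-p_i|\leq Q^{-n+O(\tau)}$. Also $|p_1\wedge\dots\wedge p_{k+2}|\geq Q^{-O(\eta)}$, by \eqref{separated}. So $V_t=\Span(p_1,\dots,p_{k+2})$ is within $Q^{-n+O(\tau)}$ of $W$, and \eqref{Vt} follows.

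\medskip
\noindent\emph{Step 4: gluing.} Let $t\in[t_0,2t_1-2\tau]$. Both $V_t$ and $g_{t,t+\tau}V_{t+\tau}$ have bases of bounded degree and height at most $Q^{O(\tau)}$. In particular, they have complexity $O(\tau)$. By \eqref{Vt} and (b), they are within $Q^{-n+O(\tau)}$ of each other. So every minor of order $k+3$ formed from the first basis and one vector of the second has modulus at most $Q^{-n+O(\tau)}$. By Liouville's inequality these minors vanish, and the two spaces are \emph{equal}. That is, $g_tV_t=g_{t+\tau}V_{t+\tau}$.

After finitely many steps we obtain $g_{t_0}V_{t_0}=g_tV_t$ for some $t\geq t_1$. This is a proper subspace, since $k<d$. As $\|g_{t_0}\|=Q^{t_0+o(1)}$ and $\tau\leq t_0$, it is annihilated by a non-zero functional $\omega$ of height at most $Q^{Ct_0}$, where the integer $C$ depends only on $\Gamma$ and $k$. The degree of $\omega$ is bounded by some $D_0$ depending only on $d$ and $\mathbb{F}$.

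Let $\hat0$ be the null vector of the boundary point $0\in\R^d$, let $\Phi=\Phi_t(s)a_t^{-1}$, and put $\omega'=\omega\circ\Phi$. The matrices $\Phi^{\pm1}$ are bounded, so $\|\omega'\|\approx\|\omega\|$ and $|\omega'(\hat0)|\approx|\omega(\hat\phi(s))|$. The functional $\omega'\circ a_t=\omega\circ g_tF_t$ vanishes on $F_t^{-1}V_t$, which passes within $Q^{-n/2}$ of $\hat0$ by \eqref{Vt}. Now $a_t$ multiplies $\hat0$ by $Q^t$ and is bounded on its orthogonal complement. Hence
\[
Q^t|\omega'(\hat0)|\leq Q^{-n/2}\|\omega'\circ a_t\|\lesssim Q^{-n/2}\big(Q^t|\omega'(\hat0)|+\|\omega\|\big).
\]
It follows that $|\omega(\hat\phi(s))|\leq Q^{-t_1}\|\omega\|$. Since $t_0$ was arbitrary, we may take $t_0\leq t_1/(C\Lambda)$ and $\sigma=Ct_0$.
\end{proof}

\subsection{Proof of Theorem \ref{equi}}\label{proofequi}

Subdivide the cube and rescale. We may then assume that $\phi$ takes values in a bounded part of $\R^d$ in a half-space model, and that $\partial_1\phi=\Theta e_1$ for a $\beta$-H\"older family of similarities $\Theta$. The restrictions of $\phi$ to lines in the first coordinate direction satisfy the assumptions of Section \ref{zoom} uniformly. We may also assume that $\int f\,d\nu=0$ and $\|f\|\leq1$.

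Let $u=f\circ v_T\circ\phi$. A \emph{segment} is a dyadic interval in the first coordinate, with the other coordinates fixed. Let $\mathbb{E}_lu(x)$ be the mean of $u$ over the segment of length $2^{-l}$ containing $x$, and put $l_0=\lfloor(1-c/2)T/\log2\rfloor$. The weight $w$ varies by $O(e^{-cT/2})$ on segments of length $2^{-l_0}$. So it suffices to find $\kappa>0$ such that $\|\mathbb{E}_{l_0}u\|_1\lesssim e^{-\kappa T}$.

If there is no such $\kappa$, then there are $T_i\geq i^2$ and functions $f_i$ for which
\[
\|\mathbb{E}_{l_0}u\|_1\geq\theta_i:=e^{-T_i/i}.
\]
Choose $Q_i=2^{q_i}$ so that $\log Q_i/T_i\to1$ and every positive integer divides $q_i$ for large $i$. We now drop the index $i$. In the ultraproduct, $\theta$ is infinitesimal, $\theta=Q^{o(1)}$ and $e^T=Q^{1+o(1)}$.

\medskip
\noindent\emph{Choosing the point.} After changing the sign of $f$ if necessary, $\mathbb{E}_{l_0}u\geq\theta/4$ on a set of measure at least $\theta/4$. From each segment of length $2^{-l_0}$ in this set, remove the maximal subsegments on which the mean is less than $\theta/8$. Since $u\leq1$, a proportion at least $\theta/8$ remains. Thus
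\begin{equation}\label{bias}
\mathbb{E}_lu(x)\geq\theta/8\quad\text{for all }l\geq l_0
\end{equation}
on a set of measure at least $\theta^2/32$.

There are at most $H^{O(1)}$ functionals of degree at most $D_0$ and height at most $H\geq2$. By \eqref{adm}, we can fix $\Lambda\in\mathbb{N}$, independent of $i$ and $H$, such that
\begin{equation}\label{dioph}
|\omega(\hat\phi(x))|>H^{-\Lambda}\|\omega\|\quad\text{for all such }\omega\neq0,
\end{equation}
outside a set of $x$ of measure $O(1/H)$. So, for large $i$, there is a set of measure at least $\theta^2/64$ on which \eqref{bias} holds, and \eqref{dioph} holds for every power of two $H\geq\theta^{-3}$.

By Fubini's theorem, some translate of the grid $Q^{-3}\Z$, on some line in the first coordinate direction, contains at least $\theta^2Q^3/64$ points of this set. Restrict $\phi$ to this line and pass to the ultraproduct. By Lemma \ref{calculus}(ii), one of these points $s$ has $\K(s)=3$. We are now in the setting of Section \ref{zoom}.

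\medskip
\noindent\emph{Using the spectral gap.} We use the exponential decay of correlations on $\Gamma\backslash G$, which holds for every lattice in $G$; see \cite{KM96,KM99}. It says that, for some $\kappa_0\in(0,1)$,
\begin{equation}\label{mixing}
\left|\int_{\Gamma\backslash G}f(Fg)f(F)\,dF\right|\lesssim\|g\|^{-\kappa_0}\|f\|^2
\end{equation}
for all $g\in G$ and all bounded Lipschitz $f$ of mean zero.

Fix a rational $n<\min\{c,\beta\}/2$, and let $t=1-n$, so that $t(1+\beta)>1$. Write $\mathbf{v}(x,h)$ for the downward unit vector at $(x,h)\in\Hd$. For bounded $x\in\R^d$, the vector $v_T(x)$ is within $O(e^{-T})$ of $\mathbf{v}(x,(1+|x|^2)e^{-T})$. Define $N=Q^{n+o(1)}$ by
\[
Q^{-t}|\phi'(s)|/N=(1+|\phi(s)|^2)e^{-T}.
\]
By Taylor's theorem, for $|r|\leq1$ the vectors $v_T(\phi(s+Q^{-t}r))$ and $\Phi_t(s)\mathbf{v}(re_1,1/N)$ are within a fixed negative power of $Q$ of each other. Apply \eqref{bias} to the segment of length $Q^{-t}\leq2^{-l_0}$ containing $s$. For some $\rho\in[0,1]$ we get
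\[
\mathcal{A}(F_t)\geq\theta/9,\qquad\text{where}\quad\mathcal{A}(F)=\int_{-\rho}^{1-\rho}f\big(F\mathbf{v}(re_1,1/N)\big)\,dr.
\]
Round $\rho$ and $\log N$ to multiples of $\theta^2$. Then $\K(\rho,N)=0$, and still $\mathcal{A}(F_t)\geq\theta/10$.

The vector $\mathbf{v}(re_1,1/N)$ is obtained from $\mathbf{v}(0,1)$ by translating by $Nre_1$ and then dilating by $1/N$. So \eqref{mixing} gives
\[
\int_{\Gamma\backslash G}\mathcal{A}(F)^2\,dF\lesssim\int_0^1\!\!\int_0^1(1+N|r-r'|)^{-\kappa_0}\,dr\,dr'\lesssim N^{-\kappa_0}.
\]
For a rational $\epsilon>0$, let
\[
\Omega=\{F\in G\mid\|F\|\leq Q^\epsilon,\ \mathcal{A}(F)\geq\theta/10\}.
\]
This set contains $F_t$ and is definable from $(\rho,N)$. The function $\mathcal{A}$ descends to $G/Z$, where it is $O(N)$-Lipschitz for a $G$-invariant metric. So $\mathcal{A}\geq\theta/20$ on the ball of radius $\theta^2/N$ about any point of $\Omega/Z$, and such a ball has volume $\approx(\theta^2/N)^{3d}$. The set $\{\|F\|\leq2Q^\epsilon\}$ maps to $\Gamma\backslash G$ with multiplicity at most $Q^{O(\epsilon)}$. By Chebyshev's inequality, a maximal $\theta^2/N$-separated subset of $\Omega/Z$ therefore has at most $Q^{(3d-\kappa_0)n+O(\epsilon)}$ elements. On the ball of radius $\theta^2/N$ about each of them, $[\jet F]_n$ takes at most $Q^{O(\epsilon)}$ values. Letting $\epsilon\to0$, we conclude that
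\[
\alpha(1-n,n)\leq(3d-\kappa_0)n.
\]
This holds for all small $n$, so Proposition \ref{key} applies. Its conclusion contradicts \eqref{dioph} with $H=Q^\sigma$, which is a power of two greater than $\theta^{-3}$. This completes the proof.

\subsection{Proof of Theorem \ref{dream}}\label{proofdream}

We may assume that $\M$ is the image of an admissible chart $\phi$. In this section $t$ and $t'$ are positive integers, and constants may depend on $y$.

Fix a large constant $L$. If $\hd(g\bo,z_t)\leq2L+2$, then $L_g\approx e^t$ and $|z-g\bo|\approx e^{-t}$. The identity
\[
|g^{-1}(z)-g^{-1}(z')|=\frac{(1-|g\bo|^2)\,|z-z'|}{|z-g\bo|\,|z'-g\bo|}
\]
then gives
\begin{equation}\label{distortion}
|g^{-1}(z)-y|\approx\frac{|z-g(y)|}{e^{-t}+|z-g(y)|}.
\end{equation}
For $\epsilon\in(0,1]$, choose an $O(1/\epsilon)$-Lipschitz function $\chi_\epsilon:T^1\Dd\to[0,1]$ as follows. It equals $1$ on vectors based within $L$ of $\bo$ whose forward endpoint is within $\epsilon$ of $y$. It vanishes unless the base point is within $L+1$ of $\bo$ and the endpoint is within $2\epsilon$ of $y$. Put $f_\epsilon=\sum_{g\in\Gamma}\chi_\epsilon\circ g^{-1}$. Only boundedly many terms are non-zero at any point. This and unfolding give
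\[
0\leq f_\epsilon\lesssim1,\qquad\|f_\epsilon\|\lesssim1/\epsilon,\qquad\int f_\epsilon\,d\nu\approx\epsilon^d.
\]
Given a sequence $(\epsilon_t)$, we write $u_t(x)=f_{\epsilon_t}(v_t(\phi(x)))$. By monotonicity, \eqref{series} converges if and only if $\sum_t(e^t\psi(Ce^t))^d$ does, for any fixed $C\geq1$.

\medskip
\noindent\emph{The convergence case.} Let $\epsilon_t=\max\{1/t,C_0e^t\psi(e^t)\}$ for a large constant $C_0$. Then $\sum\epsilon_t^d<\infty$, since $d\geq2$. For large $t$, Theorem \ref{equi} gives
\[
\int u_t\,dx\lesssim\epsilon_t^d+te^{-\kappa t}.
\]
So, for almost every $x$, we have $u_t(x)\geq1$ for only finitely many $t$.

Suppose that $z=\phi(x)$ lies in $W_y(\psi)$ but not in the countable set $\Gamma y$. Since $\psi$ tends to zero, $|z-g(y)|<\psi(L_g)$ holds for infinitely many distinct points $g(y)$. By monotonicity we may take each $g$ to minimise $L_g$ in its coset $g\,\mathrm{Stab}(y)$. The stabiliser acts cocompactly on $\partial H_y$ in the parabolic case, and on the axis in the hyperbolic case. Hence $g\bo$ is within bounded distance of the point nearest to $\bo$ on the image of this set under $g$, and so of the ray from $\bo$ to $g(y)$; compare \cite[Section 2.1]{BGSV}. Put $t=\lfloor\log L_g\rfloor$. For large $t$ we have $|z-g(y)|<\psi(e^t)\leq e^{-t}$, and so $\hd(g\bo,z_t)\leq L$ if $L$ was chosen large enough. By \eqref{distortion}, $u_t(x)\geq1$. This happens for infinitely many $t$, so such $x$ form a null set.

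\medskip
\noindent\emph{The divergence case.} Let $\epsilon_t=c_0\min\{1,e^t\psi(C_0e^t)\}$, with $C_0$ large and $c_0$ small. We use only those $t$ with $\epsilon_t\geq1/t$; the sum of $\epsilon_t^d$ over these still diverges. By \eqref{distortion}, if $u_t(x)>0$ for infinitely many such $t$, then $\phi(x)\in W_y(\psi)$.

Let $(\mathcal{G}_\ell)$ be the geodesic flow. We claim that, for integers $\ell\geq0$,
\begin{equation}\label{pairs}
\int f_\epsilon\cdot(f_{\epsilon'}\circ\mathcal{G}_\ell)\,d\nu\lesssim(\epsilon')^d\big(\epsilon^d+e^{-d\ell}\big).
\end{equation}
By unfolding, the left side is a constant multiple of $\sum_g\int\chi_\epsilon(v)\chi_{\epsilon'}(g^{-1}\mathcal{G}_\ell v)\,dv$. If the integrand is non-zero and $v$ has endpoint $z$, then $|z-y|\leq2\epsilon$ and $\hd(g\bo,z_\ell)\leq2L+2$. By volume comparison, this is possible for $O(1+(\epsilon e^\ell)^d)$ elements $g$. For small $\epsilon'$, \eqref{distortion} also gives $|z-g(y)|\lesssim\epsilon'e^{-\ell}$, so each $g$ contributes $O((\epsilon'e^{-\ell})^d)$. This proves \eqref{pairs} for $\epsilon'\leq c_0$, which is all we need.

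Fix a subcube $U$ of $[0,1]^m$, and let $\mathbb{E}$ denote the mean over $U$. Theorem \ref{equi} applies to $\phi|_U$; let $\kappa_1\leq1$ be an exponent for $c=1/2$, and put $c_1=\kappa_1/4$. For large $t$ we have $\mathbb{E}u_t\approx\epsilon_t^d$. We claim that, for some $\kappa_2>0$ and all large $t\leq t'$,
\begin{equation}\label{quasi}
\mathbb{E}(u_tu_{t'})\lesssim\epsilon_{t'}^d\big(\epsilon_t^d+e^{-d(t'-t)}\big)+e^{-\kappa_2t'}.
\end{equation}
Here $\kappa_2$ and the meaning of `large' depend on $U$, but the implicit constants do not.

If $t'-t\leq c_1t'$, apply Theorem \ref{equi} at time $t$ to the function $f_{\epsilon_t}\cdot(f_{\epsilon_{t'}}\circ\mathcal{G}_{t'-t})$, and use \eqref{pairs}. This function has norm $O(t'e^{c_1t'})$, so the error is exponentially small in $t'$. If $t'-t>c_1t'$, then $u_t$ has Lipschitz constant $O(te^t)\leq e^{(1-c_1/2)t'}$. In this case we apply Theorem \ref{equi} at time $t'$ with $c=c_1/2$, taking a constant multiple of $u_t$ as the weight. This proves \eqref{quasi}.

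Now sum over $t_*\leq t\leq t^*$, where $t_*$ is large, and write $\Sigma=\sum\epsilon_t^d$. We obtain
\[
\mathbb{E}\Big(\sum u_t\Big)\approx\Sigma,\qquad\mathbb{E}\Big(\Big(\sum u_t\Big)^2\Big)\lesssim\Sigma^2+\Sigma+O_U(1).
\]
Apply the Cauchy--Schwarz inequality and let $t^*\to\infty$. This shows that the set on which $u_t>0$ for some $t\geq t_*$ occupies a proportion of $U$ which is bounded below independently of $t_*$ and $U$. Hence
\[
\Leb\big(U\cap\phi^{-1}(W_y(\psi))\big)\gtrsim\Leb(U)
\]
for every subcube $U$. By the Lebesgue density theorem, $\phi^{-1}(W_y(\psi))$ has full measure, as required.

\begin{thebibliography}{99}\small

\bibitem{BB} M. Bays and E. Breuillard. Projective geometries arising from Elekes--Szab\'o problems. \emph{Ann. Sci. \'Ec. Norm. Sup\'er.} 54 (2021).

\bibitem{BH} T. B\'enard and W. He. Multislicing and effective equidistribution for random walks on some homogeneous spaces. Preprint (2024).

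\bibitem{BHZ} T. B\'enard, W. He and H. Zhang. Khintchine dichotomy for self-similar measures. \emph{J. Amer. Math. Soc.} 39 (2026).

\bibitem{Ber} V. Beresnevich. Rational points near manifolds and metric Diophantine approximation. \emph{Ann. of Math.} 175 (2012).

\bibitem{BDV} V. Beresnevich, D. Dickinson and S. Velani. Measure theoretic laws for lim sup sets. \emph{Mem. Amer. Math. Soc.} 179 (2006).

\bibitem{BGSV} V. Beresnevich, A. Ghosh, D. Simmons and S. Velani. Diophantine approximation in Kleinian groups: singular, extremal, and bad limit points. \emph{J. Lond. Math. Soc.} 98 (2018); arXiv:1610.05964.

\bibitem{BY} V. Beresnevich and L. Yang. Khintchine's theorem and Diophantine approximation on manifolds. \emph{Acta Math.} 231 (2023).

\bibitem{BG} E. Bombieri and W. Gubler. \emph{Heights in Diophantine Geometry}. Cambridge University Press, 2006.

\bibitem{FS} J. M. Fraser and L. Stuart. Refined horoball counting and conformal measure for Kleinian group actions. arXiv:2202.09178.

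\bibitem{GR} H. Garland and M. S. Raghunathan. Fundamental domains for lattices in ($\R$-)rank 1 semisimple Lie groups. \emph{Ann. of Math.} 92 (1970).

\bibitem{Hru} E. Hrushovski. On pseudo-finite dimensions. \emph{Notre Dame J. Form. Log.} 54 (2013).

\bibitem{KV} V. A. Kaimanovich and A. M. Vershik. Random walks on discrete groups: boundary and entropy. \emph{Ann. Probab.} 11 (1983).

\bibitem{KL} O. Khalil and M. Luethi. Random walks, spectral gaps, and Khintchine's theorem on fractals. \emph{Invent. Math.} 232 (2023).

\bibitem{KM96} D. Y. Kleinbock and G. A. Margulis. Bounded orbits of nonquasiunipotent flows on homogeneous spaces. \emph{Amer. Math. Soc. Transl. Ser. 2} 171 (1996).

\bibitem{KM98} D. Y. Kleinbock and G. A. Margulis. Flows on homogeneous spaces and Diophantine approximation on manifolds. \emph{Ann. of Math.} 148 (1998).

\bibitem{KM99} D. Y. Kleinbock and G. A. Margulis. Logarithm laws for flows on homogeneous spaces. \emph{Invent. Math.} 138 (1999).

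\bibitem{KMer} D. Kleinbock and K. Merrill. Rational approximation on spheres. \emph{Israel J. Math.} 209 (2015).

\bibitem{Lin} Z. Lin. Polynomially effective equidistribution for certain unipotent subgroups in quotients of perfect Lie groups. arXiv:2511.15696.

\bibitem{LMW} E. Lindenstrauss, A. Mohammadi and Z. Wang. Effective equidistribution for some one parameter unipotent flows. \emph{Ann. of Math.} 204 (2026).

\bibitem{LMWY} E. Lindenstrauss, A. Mohammadi, Z. Wang and L. Yang. Effective equidistribution in rank 2 homogeneous spaces and values of quadratic forms. arXiv:2503.21064.

\bibitem{LMY} E. Lindenstrauss, A. Mohammadi and L. Yang. Polynomially effective equidistribution for unipotent orbits in products of $\mathrm{SL}_2$ factors. arXiv:2601.09983.

\bibitem{LS} N. Lutz and D. M. Stull. Projection theorems using effective dimension. \emph{Proceedings of MFCS} (2018).

\bibitem{Pat} S. J. Patterson. Diophantine approximation in Fuchsian groups. \emph{Philos. Trans. Roy. Soc. London Ser. A} 282 (1976).

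\bibitem{Rag} M. S. Raghunathan. \emph{Discrete Subgroups of Lie Groups}. Springer, 1972.

\bibitem{Shah1} N. A. Shah. Limiting distributions of curves under geodesic flow on hyperbolic manifolds. \emph{Duke Math. J.} 148 (2009).

\bibitem{Shah2} N. A. Shah. Asymptotic evolution of smooth curves under geodesic flow on hyperbolic manifolds. \emph{Duke Math. J.} 148 (2009).

\bibitem{SV} B. Stratmann and S. L. Velani. The Patterson measure for geometrically finite groups with parabolic elements, new and old. \emph{Proc. London Math. Soc.} 71 (1995).

\bibitem{Sul} D. Sullivan. Disjoint spheres, approximation by imaginary quadratic numbers, and the logarithm law for geodesics. \emph{Acta Math.} 149 (1982).

\bibitem{Ven} A. Venkatesh. Sparse equidistribution problems, period bounds and subconvexity. \emph{Ann. of Math.} 172 (2010).

\bibitem{Yang} L. Yang. Effective version of Ratner's equidistribution theorem for $\mathrm{SL}(3,\R)$. \emph{Ann. of Math.} 202 (2025).

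\end{thebibliography}
\end{document}
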